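\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\intt}{{\rm int\,}}
\newcommand{\se}{\stackrel{s}{\hookrightarrow}}
\newcommand{\cob}{\rightsquigarrow}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A braid criterion for symplectic embeddings in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to an arbitrarily small rescaling, a monotone toric domain in $\R^4$ embeds symplectically into another precisely when braids read off from their moment regions differ by a quasipositive factor. For ellipsoids this is equivalent to Hofer's condition, but the criterion remains sharp for polydiscs and in other cases where the ECH capacities are not. It comes from a necessary and sufficient condition, valid for all star-shaped domains in $\R^4$, in terms of cobordisms of transverse links.
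\end{abstract}

\maketitle

\section{Introduction}

Call a nonempty compact set $\Om\subset[0,\infty)^2$ {\bf monotone} if it is the closure of its interior and contains $[0,x]\times[0,y]$ whenever it contains $(x,y)$. It defines the toric domain
$$
X_\Om:=\{z\in\C^2:(\pi|z_1|^2,\pi|z_2|^2)\in\Om\}.
$$
Ellipsoids, polydiscs and all concave toric domains are of this kind. We write $X\se Y$ if $X$ embeds symplectically in $Y$, and put $tX:=\{\sqrt t\,z:z\in X\}$, so that $tX_\Om=X_{t\Om}$.

A {\bf lattice path} $\La$ runs from an integer point on the positive $y$-axis to one on the positive $x$-axis along primitive integer vectors $(p_1,-q_1),\dots,(p_n,-q_n)$ with $p_k,q_k\ge0$. It is {\bf admissible} if no edge has slope $0$, $-1$ or $\infty$. Let $\Om(\La)$ be the part of the quadrant on or below $\La$. A family of paths $\La_t$ {\bf approximates} $\Om$ if for each $\eps>0$ we have $(1-\eps)t\Om\subset\Om(\La_t)\subset(1+\eps)t\Om$ for all large $t\in\R$. Admissible approximations always exist: use edges $(m,-1)$ and $(1,-m)$ with $2\le m\le\sqrt t$.

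An admissible path determines a braid $\beta(\La)$ on $\sum p_k$ strands. Take $n$ concentric circles, numbered from the center, put $p_k$ equally spaced points on the $k$th, and turn that circle through the angle $2\pi q_k/p_k$. More generally, for $0\le j\le n$, perform the braid of the first $j$ edges in one small disc. In a second disc perform the braid of the reflected remaining edges $(q_n,-p_n),\dots,(q_{j+1},-p_{j+1})$, while translating this disc once counterclockwise around the first. Call the result $\beta_j(\La)$. Thus $\beta_n(\La)=\beta(\La)$.

Recall that a braid is {\bf quasipositive} if it is a product of conjugates of the standard generators $\sigma_i$. For braids $\beta,\gamma$ we write $\beta\le\gamma$ if $\gamma$ has at least as many strands as $\beta$ and, after trivial strands are added to $\beta$, is conjugate to $\beta Q$ with $Q$ quasipositive. We write $\La\preccurlyeq\La'$ if $\beta_j(\La)\le\beta(\La')$ for some $j$.

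\begin{thm}\label{thm:braid}
Let $\La_t,\La'_t$ be any admissible approximations of the monotone regions $\Om,\Om'$. Then $rX_\Om\se X_{\Om'}$ for every $r<1$ if and only if, for every $r<1$,
$$
\La_{rt}\preccurlyeq\La'_t\quad\text{for all large }t.
$$
\end{thm}

The model for this statement is McDuff's solution \cite{M} of the Hofer conjecture: $\intt E(a,b)\se E(c,d)$ if and only if $\Nn(a,b)\preccurlyeq\Nn(c,d)$. Here $\Nn(a,b)$ lists the numbers $ma+nb$, $m,n\ge0$, in order, and the lists are compared term by term. These numbers are the ECH capacities of Hutchings \cite{H}. Cristofaro-Gardiner \cite{CG} showed that ECH capacities remain sharp when the source is a concave toric domain and the target is a convex one. They are no longer sharp when the source is a polydisc \cite{H,HL}. For such problems there are finer obstructions, which are optimal in particular ranges; see \cite{H2} and the recent papers \cite{Co,MST}. To our knowledge no necessary and sufficient condition was available.

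Behind Theorem \ref{thm:braid} is a criterion that needs no symmetry. Let $\la=\frac12\sum(x_idy_i-y_idx_i)$ and $\om=d\la$. A {\bf star-shaped domain} is a compact domain $X\subset\C^2$ whose smooth boundary is transverse to the radial vector field. We identify $\partial X$ radially with $S^3$, and call an oriented link in it {\bf transverse} if $\la>0$ along it.

By a {\bf curve} we mean a properly immersed symplectic surface whose only singularities are nodes, given by $z_1z_2=0$ in a Darboux chart. A curve $C$ meets $\partial X$ {\bf positively} if it does so transversally, away from its nodes, and $\partial(C\cap X)$ is a transverse link. For transverse links we write $K\cob L$ if there is a symplectic {\bf cobordism} from $K$ to $L$, that is, a curve in $\C^2\smallsetminus0$ equal to the cone on $K$ near $0$ and to the cone on $L$ near $\infty$. This relation involves no sizes. It depends only on the transverse isotopy classes of $K$ and $L$.

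For a uniformly discrete set $Z\subset\C$ consider the {\bf grid} $G(Z):=(Z\times\C)\cup(\C\times Z)$, and put $G:=G(\Z[i])$. A family of {\bf grid links} for $X$ is a family
$$
K_t(X)=C_t\cap\partial(tX),\qquad t\gg0,
$$
where $C_t$ is a curve that meets $\partial(tX)$ positively and equals $G$ outside the collar $(1+\eps_t)tX\smallsetminus(1-\eps_t)tX$, with $\eps_t\to0$. Every star-shaped domain has such a family (Lemma \ref{le:grid}).

\begin{thm}\label{thm:link}
Let $X,Y\subset\C^2$ be star-shaped domains, with any choice of grid links. Then $rX\se Y$ for every $r<1$ if and only if, for every $r<1$,
$$
K_{rt}(X)\cob K_t(Y)\quad\text{for all large }t.
$$
\end{thm}

Embeddings yield cobordisms by Donaldson's construction \cite{D}, in the forms due to Auroux \cite{A} and Mohsen \cite{Mo}. Cobordisms yield embeddings by the inflation of Lalonde--McDuff \cite{LM}. The point is that a curve which is a grid at both ends can always be inflated without limit, and that inflating a grid reproduces the standard form. The closest precedent is Opshtein's correspondence \cite{O} between ellipsoid packings and singular symplectic curves. Product grids are used in a related way by Opshtein--Schlenk \cite{OS}.

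Symplectic cobordisms of links were studied by Etnyre--Golla \cite{EG}, and embeddings accompanied by such a cobordism by Hutchings--Roy--Weiler--Yao \cite{HRWY}. To pass from cobordisms to braids we prove a relative version of the theorem of Rudolph \cite{R} and Boileau--Orevkov \cite{BO}, which treats the case where $K$ is empty.

\begin{example}\label{ex:1}
(i) For the ellipsoid $E(a,b)$ we may take $\La_t$ to be a single edge $(p,-q)$, with $p,q$ coprime and $(p,q)/t\to(a,b)$. Its two braids are $(\sigma_1\cdots\sigma_{p-1})^q$ and $(\sigma_1\cdots\sigma_{q-1})^p$. Together with \cite{M}, Theorem \ref{thm:braid} shows that Hofer's order on the sequences $\Nn(a,b)$ is the large scale limit of the relation $\le$ on torus braids.

(ii) For the polydisc $P(1,2)$ we may take the two edges $(m,-1),(1,-2m)$, where $m=\lfloor t\rfloor$. By \cite{HL} this polydisc requires a ball of capacity $3$, whereas its ECH capacities allow capacity $2$. So the braids contain more information than these capacities.

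(iii) Let $Y$ be any star-shaped domain. By Bennequin \cite{B}, $K_t(Y)$ is the closure of some braid $\gamma_t$. Let $\Delta_p^2=(\sigma_1\cdots\sigma_{p-1})^p$ be the full twist. We show at the end of the paper that the Gromov width of $Y$ equals
$$
\lim_{t\to\infty}\tfrac1t\max\{p:\Delta_p^2\le\gamma_t\}.
$$
\end{example}

\begin{rmk}
(i) One half of Theorem \ref{thm:braid} is finite: a single relation $\La\preccurlyeq\La'$ produces an embedding, at the cost of one lattice unit at each end (Proposition \ref{prop:finite}). In the other half we have no bound on how large $t$ must be. Thus, unlike Hofer's condition, the criterion does not by itself give a procedure for computing optimal embeddings.

(ii) Our arguments are four-dimensional. They leave open the higher dimensional ellipsoid problem raised in \cite{M}.
\end{rmk}

\section{Combinatorics}

This section translates lattice paths and braids into links and cobordisms. We first record some standard facts; cf.\ \cite[\S2]{EG}. A node can be removed within an arbitrarily small ball, by replacing $z_1z_2=0$ with $z_1z_2=\delta\chi(z)$ for a bump function $\chi$ and small $\delta$. Cobordisms can be rescaled and stacked, so $\cob$ is transitive.

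\begin{lemma}\label{le:cone}
\begin{itemize}
\item[(i)] A curve that meets $\partial X$ positively in $K$ can be changed, arbitrarily near $\partial X$, so that it equals the cone on $K$ near $\partial X$.
\item[(ii)] Transversally isotopic links are joined by a cobordism made of disjoint annuli.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\C^2\smallsetminus0=\R\times\partial X$ and $\om=d(e^s\la_0)$, where $\la_0=\la|_{\partial X}$. Given links $c_s(\theta)$ and a function $h$, the surface $(s,c_{h(s)}(\theta))$ is symplectic if
$$
\la_0(\partial_\theta c)+h'\,d\la_0(\partial_sc,\partial_\theta c)>0 .
$$
In (i), let $c_s$ be the slices of the curve for small $|s|$. The inequality holds when $h'=0$ and when $h'=1$, hence for $h'\in[0,1+\eta]$ with $\eta>0$ small. Choose such an $h$ with $h=0$ near $0$ and $h(s)=s$ outside a small interval. In (ii), let $c_s$ be the isotopy and take $h'$ small.
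\end{proof}

Use the coordinates $\mu_i=\pi|z_i|^2$ and $\theta_i\in\R/\Z$, so that $\la=\sum\mu_id\theta_i$. Given a lattice path $\La$, choose $0<x_1<\dots<x_n<1$. On the torus $\mu=(x_k,1-x_k)$ take a linear circle with direction $q_k\partial_{\theta_1}+p_k\partial_{\theta_2}$. We call $(q_k,p_k)$ the {\bf direction} of the $k$th edge. These circles form a transverse link $K(\La)$, which is well defined up to transverse isotopy.

Let $(w,z)$ be unitary coordinates, and regard a braid $\beta$ as a multivalued function $S^1\to\C$. Its {\bf closure} is the transverse link whose cone is
\begin{equation}\label{eq:cone}
z=\eps|w|\,\beta(\arg w),\qquad 0<\eps\ll1,
\end{equation}
and its {\bf axis} is the Hopf circle $w=0$.

\begin{lemma}\label{le:axis}
Let $\La$ be admissible, and let $U$ be a Hopf circle lying over $\mu=(x,1-x)$, where $x\in[0,1]$ differs from every $x_k$. Put $j=\#\{k:x_k<x\}$. Then $K(\La)\cup U$ is transversally isotopic to the closure of $\beta_j(\La)$ together with its axis.
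\end{lemma}

\begin{proof}
Let $U=\{w=0\}$. Slide $x_1,\dots,x_j$ towards $0$ and the other $x_k$ towards $1$. Since $p_k,q_k\ge1$, the components become $C^1$-close to positive covers of the Hopf circles $z_1=0$ and $z_2=0$ respectively. Hence $\arg w$ increases along them. Shrinking $z$ is then a transverse isotopy to a link of the form \eqref{eq:cone}.

To identify the braid, intersect the cone with the lines $w=e^{i\theta}$. The points near $z_1=0$, measured by $z_1$, trace out the braid of the first $j$ edges. The points near $z_2=0$, measured by $z_2$, trace out the braid of the reflected remaining edges. The two clusters go once around each other, because their centers lie on two complex lines through $0$.
\end{proof}

\begin{lemma}\label{le:qp}
If $\beta\le\gamma$, then there is a cobordism from the closure of $\beta$ to that of $\gamma$.
\end{lemma}

\begin{proof}
We follow Rudolph's construction \cite{R}. Over $0<|w|\le1$ take the multivalued function $|w|\beta(\arg w)$, together with a large constant for each added strand. Extend it over $1\le|w|\le2$ with one branch point, modelled on $z=z_0+c\sqrt{w-w_0}$, for each factor of $Q$. The braid at $|w|=2$ is then conjugate to $\gamma$, so the function can be continued to equal $|w|\gamma(\arg w)$ for $|w|\ge3$. It is holomorphic near the branch points and has bounded derivative elsewhere. Hence its graph becomes symplectic once we multiply it by a small $\eps$.
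\end{proof}

The direction $v$ of an edge that is neither horizontal nor vertical is a Farey sum $v=a+b$, where $a,b\in\Z_{\ge0}^2$ and $\det(a,b)=1$. Replace this edge by two edges with directions $a,b$, in that order. This lowers the path across a triangle whose only lattice points are its vertices. The order $b,a$ raises the path across such a triangle. Call the resulting paths $\La_\downarrow$ and $\La_\uparrow$.

\begin{lemma}\label{le:farey}
We have $K(\La_\downarrow)\cob K(\La)\cob K(\La_\uparrow)$.
\end{lemma}

\begin{proof}
Put $m_a=a\cdot\mu$, $m_b=b\cdot\mu$ and $\theta=\phi_aa+\phi_bb$. Then $\om=dm_a\wedge d\phi_a+dm_b\wedge d\phi_b$. Fix a point $m^0$ on the ray that carries the given component of the cone on $K(\La)$, and put
$$
u_a=\exp2\pi\bigl((m_a-m_a^0)/\eps+i\phi_a\bigr),\qquad
u_b=\exp2\pi\bigl((m_b-m_b^0)/\eps+i\phi_b\bigr).
$$
These coordinates define an $\om$-compatible complex structure, so the pair of pants $u_a+u_b=1$ is symplectic. Its ends converge exponentially to cylinders. These are swept out by circles of directions $a$, $b$, $v$ over the rays from $m^0$ along $(-1,0)$, $(0,-1)$, $(1,1)$. For small $\eps$ we can make the ends exactly cylindrical outside a small neighborhood of $m^0$.

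A cylinder swept out by a circle of direction $c$ over a path is symplectic if $d(c\cdot\mu)\ne0$ along the path. So we may bend the first two legs until they run radially to $0$, and the third until it runs radially to $\infty$. All this takes place in a thin sector that avoids the other components. The $a$-leg has the smaller value of $m_a/m_b$, and hence of $\mu_1/\mu_2$. This gives the first cobordism. The second comes in the same way from $u_a^{-1}+u_b^{-1}=1$.
\end{proof}

Repeating either move turns $\La$ into a {\bf staircase}, that is, a path with only horizontal and vertical edges. We obtain staircases $\La^-$ below $\La$ and $\La^+$ above it, with
\begin{equation}\label{eq:stair}
K(\La^-)\cob K(\La)\cob K(\La^+).
\end{equation}
Every lattice point in the closed region between $\La$ and $\La^\pm$ lies on $\La^\pm$. Hence the unit lattice squares under $\La^-$ are those contained in $\Om(\La)$, and the squares under $\La^+$ are those that meet its interior. Denote the two unions of squares by $\Om^-(\La)$ and $\Om^+(\La)$.

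Staircase links are cut out by grids. Call $\Om$ {\bf strictly monotone} if it is bounded by the axes and the graph of a smooth function with negative derivative. Then $X_\Om$ is star-shaped. A line $z_1=c$ through its interior meets $\partial X_\Om$ positively in a circle of direction $(0,1)$, and a line $z_2=c$ does so in a circle of direction $(1,0)$. We use this in two ways.

\begin{itemize}
\item[(a)] Given a staircase $S$, choose a strictly monotone region $\Om_S$ whose outer boundary lies within $1/8$ of $S$. Let $Z_0=\{\sqrt{(i-1/2)/\pi}:1\le i\le N\}$ with $N$ large. Then $G(Z_0)$ meets $\partial X_{\Om_S}$ positively in $K(S)$.
\item[(b)] If $\Om$ is strictly monotone, then $G$ meets $\partial(tX_\Om)$ positively in a link isotopic to $K(S_t)$ for some staircase $S_t$. (For the discrete set of $t$ at which the boundary contains a node or is tangent to a line, first dilate $G$ slightly in a thin collar.) A disc of area $x$ about $0$ contains $x+O(\sqrt x+1)$ points of $\Z[i]$. Hence the $S_t$ approximate $\Om$, and the $K(S_t)$ are grid links for $X_\Om$.
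\end{itemize}

\begin{cor}\label{cor:mono}
If $\Om(\La)+[0,3]^2\subset\Om(\La')$, then $K(\La)\cob K(\La')$.
\end{cor}

\begin{proof}
The regions given by (a) for $\La^+$ and $(\La')^-$ are nested. By Lemma \ref{le:cone}, the part of $G(Z_0)$ between the two boundaries gives $K(\La^+)\cob K((\La')^-)$. Combine this with \eqref{eq:stair}.
\end{proof}

\section{Proof of Theorem \ref{thm:link}}

We rely on two known results. For the first, let $(M,\om)$ be closed, let $J$ be a compatible almost complex structure, and let $\Ll$ be a Hermitian line bundle with a connection of curvature $-2\pi i\om$. Measure derivatives of sections of $\Ll^k$ in the metric $k\om(\cdot,J\cdot)$. Sections $u_k$ are {\bf asymptotically holomorphic} if $u_k$ is bounded in $C^2$ and $\sqrt k\,\bar\partial u_k$ is bounded in $C^1$. They are {\bf uniformly transverse} if there is $\eta>0$ such that, for large $k$, the map $\nabla u_k$ has a right inverse of norm at most $1/\eta$ wherever $|u_k|<\eta$. If both conditions hold, the zero sets are symplectic for large $k$, with tangent planes that tend to complex lines.

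\begin{prop}[\cite{D,A,Mo}]\label{prop:don}
For every $\eps>0$, an asymptotically holomorphic sequence is within $C^1$-distance $\eps$ of one that is also uniformly transverse. The same holds for uniform transversality along a closed real hypersurface $H$, where the condition is imposed at points of $H$ on the restriction of $\nabla u_k$ to $TH\cap JTH$.
\end{prop}

The second statement is \cite[\S2.2]{Mo}. The other result we need is due to Gromov and McDuff.

\begin{prop}[{\cite[Thm.~9.4.2]{MS}}]\label{prop:gro}
Let $\om'$ be a symplectic form on $\C^2$, let $V$ be compact and star-shaped, and let $\psi$ be a symplectomorphism from $(\C^2\smallsetminus V,\om)$ onto the complement of a compact set in $(\C^2,\om')$. Then there is a symplectomorphism $(\C^2,\om)\to(\C^2,\om')$ that equals $\psi$ outside any prescribed neighborhood of $V$.
\end{prop}

For a map $\phi$ put $\phi_k(z)=\sqrt k\,\phi(z/\sqrt k)$.

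\begin{lemma}\label{le:grid}
Let $X,Y$ be star-shaped domains.
\begin{itemize}
\item[(i)] $X$ has a family of grid links.
\item[(ii)] Let $\phi:X\to\intt Y$ be a symplectic embedding and let $r<1$. For all large integers $k$ there is a curve that equals $\phi_k(G)$ in $\phi_k(rkX)$ and equals $G$ outside $kY$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Ll$ be the trivial bundle over $\C^2$ with connection $d-2\pi i\la$. If $\vartheta$ is the Weierstrass sigma function of $\Z[i]$, then
$$
s=\vartheta(z_1)\vartheta(z_2)e^{-\pi|z|^2/2}
$$
is a holomorphic section of $\Ll$ with zero set $G$. Translations lift to connection preserving automorphisms of $\Ll$. Let $s'$ be the translate of $s$ by $\frac12(1+i,1+i)$, which does not vanish at the nodes of $G$. Lattice translations multiply $s$ and $s'$ by constants of modulus one, so all local estimates for these sections are uniform.

Near a node, $s/s'$ is the product of two holomorphic coordinates. Away from the nodes $s$ vanishes transversally. We can therefore fix a small $\delta>0$ with the following two properties. First, $s_\delta:=s+\delta s'$ is uniformly transverse. Second, the zero set of $s+\delta\chi s'$ is a curve for every $\chi:\C^2\to[0,1]$ that has $|d\chi|\le1$ and is constant on the ball of radius $1/4$ about each node.

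Dilation by $\sqrt k$ identifies $(k\om,\Ll^k)$ with $(\om,\Ll)$, and so turns $s_\delta$ into an asymptotically holomorphic sequence, for which we keep the same name. Suppose that on some shell $r_2X\smallsetminus r_1X$ the structure $J$ is the standard one $J_0$, and that an asymptotically holomorphic sequence $u_k$ is sufficiently $C^1$-close to $s_\delta$ there. Then for large $k$ {\it the zero set of $u_k$ can be joined to the grid across the shell}, in either direction. Indeed, on one half of the shell we pass from $u_k$ to $s_\delta$ by a fixed cutoff function, which preserves uniform transversality. On the other half we pass from $s_\delta$ to $s$ by a function $\chi$ as above.

Regard a large ball as a subset of $\C P^2$ with an integral symplectic form. Then $\Ll$ extends over $\C P^2$, and Proposition \ref{prop:don} applies.

For (ii), increase $r$ so that $\phi(X)\subset\intt rY$. Choose $J$ equal to $\phi_*J_0$ on $\phi(X)$ and to $J_0$ on $Y\smallsetminus rY$. Since $X$ is simply connected, $\phi$ lifts to a connection preserving map of $\Ll$. Take $\phi_*s_\delta$ on $\phi(X\smallsetminus rX)$ and $s_\delta$ on $Y\smallsetminus rY$. Multiply them by fixed cutoff functions equal to $1$ on smaller shells, and extend by zero. Perturb this sequence to be uniformly transverse. Keep the part of its zero set between the two smaller shells, and join it across them to the two grids.

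For (i), fix a collar of $\partial X$. Choose $J$ that preserves $\xi=\ker\la|_{\partial X}$ and equals $J_0$ outside a much thinner collar. Cut off $s_\delta$ so that it vanishes on the thinner collar and outside the fixed one, but is unchanged on a shell on each side of $\partial X$. Perturb it to be uniformly transverse, and then by a much smaller amount to be uniformly transverse along $\partial X$ as well. Join the zero set to the grid across both shells.

A $J$-complex line transverse to $\xi$ meets $\partial X$ positively. So for large $k$ the dilated curve meets $\partial(kX)$ positively. Because the estimates are uniform, it also meets $\partial(tX)$ positively for $k\le t\le k+1$. Finally, let the fixed collar shrink slowly as $t\to\infty$.
\end{proof}

The next lemma is the key step. It imposes no connectedness or numerical condition on the curve. We write $dA_i$ for the area form of the $z_i$-plane.

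\begin{lemma}\label{le:infl}
Let $A_-,A_+\subset\C^2$ be disjoint closed sets, with $A_-$ and $\C^2\smallsetminus A_+$ bounded. Suppose that some curve $C$ equals a grid $G(Z_\pm)$ near $A_\pm$. Then there is a closed $2$-form $\tau$ such that $\kappa\om+\tau$ is symplectic for all $\kappa>0$, and
$$
\tau=\sum_{c\in Z_\pm}\bigl(b(z_1-c)\,dA_1+b(z_2-c)\,dA_2\bigr)\quad\text{on }A_\pm .
$$
Here $b\ge0$ has integral $1$ and is supported in an arbitrarily small disc about $0$.
\end{lemma}

\begin{proof}
Remove the finitely many nodes outside $A:=A_-\cup A_+$. Choose a compact subsurface $C^0\subset C\smallsetminus A$ with smooth boundary, whose interior contains all of $C$ except for a part lying in a neighborhood of $A$ where $C$ equals the grids. Each boundary circle of $C^0$ is then a simple closed curve in a complex line. Outside $C^0$ and near its boundary, the constant vectors $\partial_{z_1},\partial_{z_2}$ trivialize the tangent and normal bundles of $C$.

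We claim that on each component $T$ of $C^0$ the relative Euler number $e$ of the normal bundle is nonnegative. Let $T$ have genus $g$ and $\ell$ boundary circles. Orient the $i$th circle as the boundary of $T$, let $\epsilon_i=\pm1$ be its turning number in its line, and let $a_i>0$ be the area it encloses there. By the Poincar\'e--Hopf theorem, the relative Euler number of the tangent bundle of $T$ is $\chi(T)-\sum\epsilon_i$. The two Euler numbers add up to the relative Chern number of $T\C^2|_T$, which is zero. Hence
\begin{equation}\label{eq:euler}
e=-\chi(T)+\sum_{i=1}^\ell\epsilon_i=2g-2+\sum_{i=1}^\ell(1+\epsilon_i).
\end{equation}
By Stokes' theorem, $\sum\epsilon_ia_i=\int_T\om>0$. So some $\epsilon_i$ equals $1$, and \eqref{eq:euler} gives $e\ge0$.

The normal bundle ${\rm pr}:\nu\to C$ of the immersion therefore has a unitary connection that is trivial outside a compact part of $\intt C^0$ and has curvature $\Theta\ge0$. Normalize the connection form $\alpha$ to have period $1$, with $d\alpha=-{\rm pr}^*\Theta$, and put $\rho(v)=\pi|v|^2$ for $v\in\nu$. The symplectic neighborhood theorem gives an immersion of a thin disc bundle of $\nu$ that pulls $\om$ back to ${\rm pr}^*\om+d(\rho\alpha)$ and is the obvious product map outside $C^0$. Make the discs so small that the tube over $C^0$ avoids $A$ and the only overlaps occur near the nodes.

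Let $f(\rho)$ decrease from $1$ near the zero section to $0$ near the edge of the tube. The form
$$
\tau=-d(f\alpha)=-f'\,d\rho\wedge\alpha+f\,{\rm pr}^*\Theta
$$
extends smoothly over the zero section. Near a node we add the contributions of the two branches. Then $\tau$ has the required form on $A$. Near the nodes $\kappa\om+\tau$ is a product of area forms. Elsewhere in the tube it equals
$$
(\kappa-f')\,d\rho\wedge\alpha+{\rm pr}^*\bigl(\kappa(\om-\rho\Theta)+f\Theta\bigr).
$$
This is nondegenerate for every $\kappa>0$ once the tube is so thin that $\om-\rho\Theta>0$ on $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Suppose first that $rX\se Y$ for all $r<1$, and fix $r$. Choose $r<r_1<r_2<1$, $r_3<1$ and a symplectic embedding $\phi:r_2X\to\intt r_3Y$. After composing with a Hamiltonian diffeomorphism supported in $\intt r_3Y$, we may assume that $\phi$ is the identity near $0$.

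For large $t$ and $k=\lfloor t\rfloor$, Lemma \ref{le:grid}(ii) gives a curve equal to $\phi_k(G)$ in $\phi_k(r_1kX)$ and to $G$ outside $r_3kY$. The collars used to define $K_{rt}(X)$ and $K_t(Y)$ lie inside $r_1kX$ and outside $r_3kY$ respectively. So we can insert the corresponding modifications of $G$, transporting the first by $\phi_k$. Using Lemma \ref{le:cone}, replace the part inside $\phi_k(rtX)$ by the image of the cone on $K_{rt}(X)$, and the part outside $tY$ by the cone on $K_t(Y)$. The result is the required cobordism.

For the converse we prove the following stronger statement.
\begin{equation}\label{eq:strong}
\text{If $K_{rt}(X)\cob K_t(Y)$ for arbitrarily large $t$, then $r'X\se Y$ for all $r'<r$.}
\end{equation}
Fix $\eps>0$ and take such a $t$, large compared with $1/\eps$. By Lemma \ref{le:cone}, we can cap the inner end of the cobordism with a small copy of the curve in $rtX$ that defines $K_{rt}(X)$. Likewise we replace the outer end by a large copy of the curve outside $tY$ that defines $K_t(Y)$. For suitable $c_-\ll1\ll c_+$, the resulting curve equals the grid $c_\pm G$ near $A_\pm$, where
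$$
A_-=c_-(1-\eps)rtX,\qquad A_+=\C^2\smallsetminus\intt c_+(1+\eps)tY.
$$
Let $\om'=\kappa\om+\tau$ be given by Lemma \ref{le:infl}. After undoing the dilations, $\om'$ becomes $g_\pm(z_1)dA_1+g_\pm(z_2)dA_2$ on $A_\pm$. Here $g_\pm$ is a positive $\Z[i]$-periodic function with mean $m_\pm=1+\kappa c_\pm$.

For any such function $g$ with mean $m$, put $\bar g(x)=\int_0^1g(x,y)\,dy$ and
$$
h(x,y)=\Bigl(\frac1m\int_0^x\bar g,\ \ \frac1{\bar g(x)}\int_0^yg(x,\cdot)\Bigr).
$$
This diffeomorphism of $\C$ satisfies $h^*(m\,dA)=g\,dA$ and changes each real coordinate by at most $1$. Thus the maps $h_\pm\times h_\pm$ take our two product forms to $m_\pm\om$, and move points by at most $2$. This is negligible compared with $\eps\sqrt t$.

It follows that $((1-2\eps)rtX,m_-\om)$ embeds in $(A_-,\om')$. Similarly, the complement of $(1+2\eps)tY$, with the form $m_+\om$, is symplectomorphic to a neighborhood of infinity contained in $(A_+,\om')$. By Proposition \ref{prop:gro}, the set $(\C^2\smallsetminus A_+,\om')$ embeds in $((1+3\eps)tY,m_+\om)$. Since it contains $A_-$, we get
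$$
m_-(1-2\eps)rX\se m_+(1+3\eps)Y.
$$
The number $\kappa$ is chosen after $c_\pm$, so $m_\pm$ can be taken arbitrarily close to $1$. This proves \eqref{eq:strong}.
\end{proof}

\section{Proof of Theorem \ref{thm:braid}}

For toric domains the last argument has an exact version.

\begin{prop}\label{prop:finite}
Let $\La,\La'$ be admissible. If $\La\preccurlyeq\La'$, then
$$
X_{\Om^-(\La)}\se(1+\eps)X_{\Om^+(\La')}\quad\text{for all }\eps>0.
$$
\end{prop}

\begin{proof}
Put $S=\La^-$ and $S'=(\La')^+$. Lemmas \ref{le:axis} and \ref{le:qp} and \eqref{eq:stair} give $K(S)\cob K(S')$. By (a) in Section 2, we can complete this cobordism at both ends with rescaled pieces of $G(Z_0)$. Apply Lemma \ref{le:infl} as before, with $A_-$ slightly smaller than $c_-X_{\Om_S}$ and $A_+$ slightly smaller than the complement of $c_+X_{\Om_{S'}}$.

After undoing the dilations, $\kappa\om+\tau$ is again a product form on $A_\pm$. Its density $g_\pm$ is the constant $\kappa c_\pm$ plus a narrow bump of mass $1$ at each point of $Z_0$. This time choose $h_\pm:(\C,g_\pm dA)\to(\C,dA)$ to preserve area and to take circles about $0$ to circles about $0$. Then $h_\pm\times h_\pm$ takes toric domains to toric domains. It acts on each moment coordinate by an increasing function whose values at $i\pm\frac14$ are $i+O(\kappa c_\pm)$, and are at least $i$.

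The region of $A_-$ contains $(i-\frac14,j-\frac14)$ for each vertex $(i,j)$ of $S$ with $i,j\ge1$. So its image contains $\Om^-(\La)$. Each point of the region complementary to $A_+$ lies below and to the left of $(i+\frac14,j+\frac14)$ for some vertex $(i,j)$ of $S'$. So for small $\kappa$ its image lies in $(1+\eps/2)\Om^+(\La')$. Proposition \ref{prop:gro} finishes the proof.
\end{proof}

It remains to turn a cobordism into a braid relation. As in \cite{BO}, we project it along a family of $J$-holomorphic spheres. The new difficulty is to control this family at the inner end, and this is where admissibility is used.

\begin{prop}\label{prop:asc}
Let $\La$ be admissible and let $L$ be the closure of a braid $\gamma$. Then $K(\La)\cob L$ if and only if $\beta_j(\La)\le\gamma$ for some $j$.
\end{prop}

\begin{proof}
The condition is sufficient by Lemmas \ref{le:axis} and \ref{le:qp}. Conversely, let $\Sigma$ be a cobordism without nodes. For some $R$, its part in $|w|\ge R$ is the cone \eqref{eq:cone} of $\gamma$. Discard the part with $|w|>2R$. Compactify a large bidisc containing the rest to $M=S^2\times S^2$, with both factors of the same area $a$. Put $S_\infty=\{z=\infty\}$ and $F_\infty=\{w=\infty\}$. By Gromov's theorem \cite[\S9.4]{MS}, for every tame $J$ the $J$-spheres in class $[F_\infty]$ are embedded and are the fibers of a smooth fibration of $M$.

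\medskip
\noindent{\bf Step 1.} {\it A contact form adapted to $K(\La)$.}

Choose a strictly monotone region whose outward normal on the ray through $(x_k,1-x_k)$ is $(q_k,p_k)$, for each $k$. Let $X$ be its toric domain, scaled down so that $\Sigma$ is the cone on $K(\La)$ near $X$. The components of $K(\La)$ are Reeb orbits of $\partial X$.

We recall the rotation numbers of the closed orbits of $\partial X$ in a global trivialization of the contact structure \cite{GHR}. An orbit of class $(q,p)$ on a torus has rotation number $p+q$, and here $p,q\ge1$. Each of the two circles $z_i=0$ has rotation number greater than $1$. So all rotation numbers exceed $1$. Those that are at most $2$ belong to simply covered Hopf circles, namely the circles $z_i=0$ and the orbits of class $(1,1)$. Since $\La$ has no edge of slope $-1$, these circles avoid the tori that carry $K(\La)$.

Perturb $\partial X$ slightly, keeping $K(\La)$ as a union of orbits, so that all orbits of action at most $a$ are nondegenerate. Each of these is close to an orbit of the original flow and has nearly the same rotation number ${\rm rot}$. Its Conley--Zehnder index is $CZ=\lfloor{\rm rot}\rfloor+\lceil{\rm rot}\rceil$. Hence $CZ\ge3$, and an orbit with $CZ=3$ is $C^1$-close to a circle $U$ as in Lemma \ref{le:axis}.

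\medskip
\noindent{\bf Step 2.} {\it A plane with one end at the origin.}

Choose a tame $J$ that is cylindrical near $\partial X$ and for which $\Sigma\smallsetminus X$, $S_\infty$ and the spheres $\{w=c\}$, $|c|\ge R$, are holomorphic. Take $J$ generic outside $X$, away from these sets and from the collar of $\partial X$. Stretch the neck along $\partial X$. The spheres in class $[F_\infty]$ through $0$ have a subsequence that converges to a holomorphic building of genus zero, all of whose asymptotic orbits have action at most $a$ \cite{BEHWZ,CM}.

Consider the top level, which lies in the completion $M\smallsetminus0$ of $M\smallsetminus X$. By Stokes' theorem, each of its nonconstant components meets $S_\infty\cup F_\infty$. Their intersection numbers with $S_\infty$ and $F_\infty$ are nonnegative, and add up to $1$ and $0$ respectively. So there is exactly one such component $F$, and it is somewhere injective. It has $\ell\ge1$ negative ends $o_1,\dots,o_\ell$, because the building is connected and passes through $0$.

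By positivity of intersections $F$ avoids $|w|\ge R$. It is embedded, being a somewhere injective limit of embedded curves. Near $S_\infty$ it passes through the region where $J$ is generic, so its index is nonnegative \cite{W}. Since $c_1(F_\infty)=2$,
$$
0\le{\rm ind}(F)=(\ell-2)+4-\sum_iCZ(o_i)=2-\sum_i\bigl(CZ(o_i)-1\bigr).
$$
Step 1 now gives $\ell=1$ and $CZ(o_1)=3$.

Thus $F\cup\Sigma$ meets a very small copy of $\partial X$ positively, in a link transversally isotopic to $U\cup K(\La)$. By Lemmas \ref{le:cone} and \ref{le:axis}, we may change $F$ and $\Sigma$ inside that copy, keeping them disjoint there, so that near $0$ the surface $F$ is $\{w=0\}$ and $\Sigma$ is the cone \eqref{eq:cone} of some $\beta_j(\La)$. Adding the origin makes $F$ a symplectic sphere in class $[F_\infty]$. Its intersections with $\Sigma$ and $S_\infty$ are finite in number and positive. After a local isotopy of $F$ we may take them to be transverse, and then $\om$-orthogonal \cite[Lemma~2.3]{Go}.

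\medskip
\noindent{\bf Step 3.} {\it The braid monodromy.}

Since $F\cdot F=0$, a neighborhood of $F$ fibers over a small disc $D$, with central fiber $F$, by a map that equals $w$ near the origin. If $D$ is small, the fibers are symplectic spheres and meet $\Sigma$ and $S_\infty$ almost orthogonally. So there is a tame $J'$ for which all of the following are holomorphic: these fibers, $S_\infty$, the spheres $\{w=c\}$ with $|c|\ge R$, and $\Sigma$ outside a much smaller neighborhood of $0$.

Let $\Pi:M\to S^2$ be the fibration by $J'$-spheres. It extends the given fibrations near $F$ and over $|w|\ge R$, and it has $S_\infty$ as a section. Because $S_\infty\cdot S_\infty=0$, the plane bundle $M\smallsetminus S_\infty\to S^2$ has a trivialization that extends the one given by $z$ over $|w|\ge R$. In this trivialization the braid of $\Sigma$ over $|w|=R$ is $\gamma$. Its braid over $\partial D$ is conjugate to $\beta_j(\La)$, with one trivial strand added for each point of $F\cap\Sigma$.

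Over the annulus between these two circles, $\Sigma$ is a compact holomorphic curve with no component in a fiber. By positivity of intersections, $\Pi|_\Sigma$ has finite fibers and positive local degree everywhere, and its local degree is $1$ exactly where $\Sigma$ is transverse to the fiber. By Sto\"\i low's theorem it is therefore topologically a branched covering, whose branch points are the points of tangency.

Near a branch point of degree $k$, the surface $\Sigma$ is a graph over a disc in the fiber. Up to an orientation preserving homeomorphism of that disc, the $k$ points over a small loop perform a positive $1/k$ turn. The local monodromy is thus conjugate to $\sigma_1\cdots\sigma_{k-1}$. Multiplying the local monodromies gives $\beta_j(\La)\le\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:braid}]
Note that for a monotone region $\Om$ and $r<r'$ there is $\eta>0$ with $r\Om+[0,\eta]^2\subset r'\Om$. In particular, there are strictly monotone regions between $r\Om$ and $r'\Om$.

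Suppose that $\La_{rt}\preccurlyeq\La'_t$ for arbitrarily large $t$. For each $\eps>0$ and large $t$ we have $(1-\eps)rt\Om\subset\Om^-(\La_{rt})$ and $\Om^+(\La'_t)\subset(1+\eps)t\Om'$. Proposition \ref{prop:finite} then gives $r'X_\Om\se X_{\Om'}$ for all $r'<r$.

Conversely, suppose that the embeddings exist, and write a given $r<1$ as $r=u^5$. Choose strictly monotone regions with
$$
u^3\Om\subset\Om_1\subset u^2\Om,\qquad u^2\Om'\subset\Om_1'\subset u\Om'.
$$
Then $r'X_{\Om_1}\se X_{\Om_1'}$ for every $r'<1$. Let $S_t,S'_t$ be the staircases given by (b) in Section 2 for $\Om_1,\Om_1'$. For large $t$ we have
$$
K(\La_{rt})\cob K(S_{ut})\cob K(S'_t)\cob K(\La'_t).
$$
The middle cobordism comes from Theorem \ref{thm:link}, and the outer two from Corollary \ref{cor:mono}. Since $K(\La'_t)$ is the closure of $\beta(\La'_t)$, Proposition \ref{prop:asc} shows that $\La_{rt}\preccurlyeq\La'_t$.
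\end{proof}

Proposition \ref{prop:asc} allows any link at the outer end, so the target need not be toric.

\begin{prop}\label{prop:any}
Let $\La_t$ be an admissible approximation of a monotone region $\Om$, let $Y$ be a star-shaped domain, and let $\gamma_t$ be any braid with closure $K_t(Y)$. Put $r_0=\sup\{r:rX_\Om\se Y\}$. Then the condition
$$
\beta_j(\La_{rt})\le\gamma_t\quad\text{for some }j
$$
holds for all large $t$ if $r<r_0$, and fails for all large $t$ if $r>r_0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:asc} the condition means that $K(\La_{rt})\cob K_t(Y)$. Choose a strictly monotone region $\Om_1$ whose outer boundary lies strictly between those of $r\Om$ and $r_0\Om$, and let $K(S_t)$ be its grid links.

If $r<r_0$, then $K(\La_{rt})\cob K(S_t)\cob K_t(Y)$ for large $t$, by Corollary \ref{cor:mono} and Theorem \ref{thm:link}. If $r>r_0$, then $K(S_t)\cob K(\La_{rt})$ for large $t$. Were the condition to hold for arbitrarily large $t$, \eqref{eq:strong} would give $r'X_{\Om_1}\se Y$ for all $r'<1$, contrary to the definition of $r_0$.
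\end{proof}

To obtain the formula in Example \ref{ex:1}(iii), apply this to the unit ball, taking $\La_t$ to be the edge $(p,-p-1)$ with $p=\lfloor t\rfloor$. Deleting letters from a positive word gives a smaller braid for the relation $\le$, and this relation is transitive. Both braids $\beta$ of this edge therefore satisfy $\Delta_p^2\le\beta\le\Delta_{p+1}^2$, and the formula follows.

\begin{thebibliography}{BEHWZ}

\bibitem[A]{A} D. Auroux, Asymptotically holomorphic families of symplectic submanifolds, {\it Geom. Funct. Anal.} {\bf 7} (1997).

\bibitem[B]{B} D. Bennequin, Entrelacements et \'equations de Pfaff, {\it Ast\'erisque} {\bf 107--108} (1983).

\bibitem[BO]{BO} M. Boileau and S. Orevkov, Quasi-positivit\'e d'une courbe analytique dans une boule pseudo-convexe, {\it C. R. Acad. Sci. Paris} {\bf 332} (2001).

\bibitem[BEHWZ]{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, Compactness results in symplectic field theory, {\it Geom. Topol.} {\bf 7} (2003).

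\bibitem[CM]{CM} K. Cieliebak and K. Mohnke, Compactness for punctured holomorphic curves, {\it J. Symplectic Geom.} {\bf 3} (2005).

\bibitem[Co]{Co} T. Coyne, Obstructions in symplectic embedding problems for four-dimensional convex toric domains, arXiv:2610.07530.

\bibitem[CG]{CG} D. Cristofaro-Gardiner, Symplectic embeddings from concave toric domains into convex ones, {\it J. Differential Geom.} {\bf 112} (2019).

\bibitem[D]{D} S. Donaldson, Symplectic submanifolds and almost-complex geometry, {\it J. Differential Geom.} {\bf 44} (1996).

\bibitem[EG]{EG} J. Etnyre and M. Golla, Symplectic hats, arXiv:2001.08978.

\bibitem[Go]{Go} R. Gompf, A new construction of symplectic manifolds, {\it Ann. of Math.} {\bf 142} (1995).

\bibitem[GHR]{GHR} J. Gutt, M. Hutchings and V. Ramos, Examples around the strong Viterbo conjecture, {\it J. Fixed Point Theory Appl.} {\bf 24} (2022).

\bibitem[HL]{HL} R. Hind and S. Lisi, Symplectic embeddings of polydisks, {\it Selecta Math.} {\bf 21} (2015).

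\bibitem[H1]{H} M. Hutchings, Quantitative embedded contact homology, {\it J. Differential Geom.} {\bf 88} (2011).

\bibitem[H2]{H2} M. Hutchings, Beyond ECH capacities, {\it Geom. Topol.} {\bf 20} (2016).

\bibitem[HRWY]{HRWY} M. Hutchings, A. Roy, M. Weiler and Y. Yao, Anchored symplectic embeddings, arXiv:2407.08512.

\bibitem[LM]{LM} F. Lalonde and D. McDuff, The classification of ruled symplectic $4$-manifolds, {\it Math. Res. Lett.} {\bf 3} (1996).

\bibitem[M]{M} D. McDuff, The Hofer conjecture on embedding symplectic ellipsoids, {\it J. Differential Geom.} {\bf 88} (2011).

\bibitem[MS]{MS} D. McDuff and D. Salamon, {\it $J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[MST]{MST} M. Miranda, P. Salom\~ao and J. Trejos, Obstruction to symplectic embeddings between toric domains, arXiv:2608.27905.

\bibitem[Mo]{Mo} J.-P. Mohsen, Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces, {\it Ann. Fac. Sci. Toulouse Math.} {\bf 28} (2019); arXiv:1307.0837.

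\bibitem[O]{O} E. Opshtein, Symplectic packings in dimension $4$ and singular curves, {\it J. Symplectic Geom.} {\bf 13} (2015).

\bibitem[OS]{OS} E. Opshtein and F. Schlenk, Liouville polarizations and the rigidity of their Lagrangian skeleta in dimension $4$, preprint.

\bibitem[R]{R} L. Rudolph, Algebraic functions and closed braids, {\it Topology} {\bf 22} (1983).

\bibitem[W]{W} C. Wendl, Lectures on symplectic field theory, arXiv:1612.01009.

\end{thebibliography}

\end{document}
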